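# Minimizing Polynomials Over Semialgebraic Sets in Singly Exponential Degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Demmel, Nie and Powers proved that the sum of squares (SOS) relaxations built from the Karush-Kuhn-Tucker (KKT) system converge to the minimum of a polynomial on a semialgebraic set, in finitely many steps if the KKT ideal is radical. We prove that these relaxations are exact in degree $((1+t/n)d)^{Cn}$, where $n$ is the number of variables, $d$ the degree, $t$ the number of inequalities and $C$ an absolute constant. No radicality, compactness or genericity is needed. An example shows that degree $d^{n-2}$ is not enough. The main step is a singly exponential degree bound for the Positivstellensatz and for Hilbert's 17th problem, where the best previous bound was a tower of five exponentials.

## 1. Introduction

We study the problem
$$f^*=\inf\{f(x):\ g_1(x)=\dots=g_s(x)=0,\ \ h_1(x)\ge0,\dots,h_t(x)\ge0\},\tag{1.1}$$
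where $f,g_i,h_j\in\mathbb R[x_1,\dots,x_n]$ have degree at most $d$, and $d\ge2$. Its feasible set is denoted by $\mathcal F$.

Lasserre's SOS relaxations [11] approximate $f^*$ under a compactness assumption. Nie, Demmel and Sturmfels [16] avoided compactness by adding the first order optimality conditions, and Demmel, Nie and Powers [5] extended this to inequality constraints. If the global minimizers satisfy the KKT system, their bounds converge to $f^*$. The convergence is finite when the KKT ideal is radical [5, Theorem 4.1].

Finite convergence without radicality was later proved by Nie [15] for a related hierarchy under a nonsingularity condition, and by Abril Bucero and Mourrain [1] in general. Neither proof bounds the degree. Hua and Qu [9] give a small bound for finite varieties under a genericity condition, which they note rarely holds for KKT ideals. The only general bounds we know are due to Mai [14]. They rest on the effective Positivstellensatz of Lombardi, Perrucci and Roy [12], whose bound is a tower of five exponentials. The known lower bound for the Positivstellensatz is singly exponential [6].

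We recall the relaxations of [5]. Put $F=\nabla f+\sum_i\lambda_i\nabla g_i-\sum_j\nu_j\nabla h_j$. The KKT system is
$$F=0,\qquad g_i=0,\qquad \nu_jh_j=0,\qquad h_j\ge0.\tag{1.2}$$
The polynomials $F_k$, $g_i$, $\nu_jh_j$ generate the ideal $I_{KKT}\subset\mathbb R[x,\lambda,\nu]$. Let $I_{N,KKT}$ consist of the sums of multiples of these generators in which each term has degree at most $N$. For $\theta\in\{0,1\}^t$ write $h^\theta=\prod_jh_j^{\theta_j}$, and set
$$P_{N,KKT}=\Big\{\sum_\theta\sigma_\theta h^\theta:\ \sigma_\theta\text{ SOS},\ \deg(\sigma_\theta h^\theta)\le N\Big\}+I_{N,KKT},$$
$$p_N^*=\sup\{\gamma:\ f-\gamma\in P_{N,KKT}\}.$$

All our bounds are powers of
$$B=B(n,t,d)=\big((1+t/n)\,d\big)^n .$$
The main result, Theorem 5.1, is that **$p_N^*=f^*$ for all $N\ge B^C$ as soon as one global minimizer satisfies (1.2).** The bound does not depend on $s$ or on the coefficients. For $t\le nd^{O(1)}$ it is $d^{O(n)}$, which is optimal up to the constant in the exponent. We also prove the bound $B^C$ for the Positivstellensatz (Theorem 4.1) and the bound $d^{Cn}$ for Hilbert's 17th problem (Corollary 3.2).

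The proof is a dichotomy on the complex variety $w_j^2=h_j(x)$. If every point is far from its conjugate in a suitable metric, $L^2$ estimates produce an SOS certificate. If some point is close to its conjugate, a topological argument produces a real point.

Several ingredients have earlier sources. Skoda's division theorem was applied to the Nullstellensatz by Brownawell [3], whose method we follow in Lemma 4.3, and to Hermitian sums of squares by Varolin [20]. The cell complexes in Lemma 3.5 are modeled on those of Beilinson and Nori [17]. The last step of that lemma is Smith theory, as in work on the real section conjecture [18].

We write $\Sigma$ for the cone of SOS polynomials and $\rho(x)=1+|x|^2$. The symbol $O(1)$ in an exponent is an absolute constant. Note that $B\ge(t+1)d^n$, and that $\{1,\dots,t\}$ has at most $\binom{n+t}{n}\le B^2$ subsets of size at most $n$.

Section 2 collects the results we quote. Section 3 constructs certificates for strict inequalities. Section 4 derives the representations in $P_{N,KKT}$. Section 5 proves the main theorem and the lower bound, and Section 6 lists what remains open.

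## 2. Preliminaries

In the first two theorems, $U$ is a connected Stein manifold of dimension $m$ with a nowhere vanishing holomorphic $m$-form, and $d\mu$ is the volume element of that form. The function $\varphi$ is plurisubharmonic. Both theorems can be found in [4, Ch. VIII].

**Theorem 2.1 (Hörmander, Demailly).** *Let $\omega$ be a Kähler form on $U$, not necessarily complete, with $i\partial\bar\partial\varphi\ge\omega$. Let $\beta$ be a $\bar\partial$-closed $(0,1)$-form for which the right side below is finite. Then $\beta=\bar\partial v$ with*
$$\int|v|^2e^{-\varphi}d\mu\le\int|\beta|_\omega^2e^{-\varphi}d\mu .$$

**Theorem 2.2 (Skoda [19]).** *Let $p=(p_i)$ be a finite tuple of holomorphic functions on $U$, not all zero, and let $k>m$. If $v$ is holomorphic and the right side below is finite, then $v=\sum p_iv_i$ with $v_i$ holomorphic and*
$$\sum_i\int|v_i|^2|p|^{-2k}e^{-\varphi}d\mu\le\frac{k}{k-m}\int|v|^2|p|^{-2k-2}e^{-\varphi}d\mu .$$

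We combine these with a standard fact. If $q$ is holomorphic off an algebraic hypersurface of $\mathbb C^m$ and $|q|^2\rho^{-\kappa}$ is Lebesgue integrable, then $q$ is a polynomial of degree at most $\kappa$.

**Theorem 2.3 (Kollár [10]).** *Let $q_1,\dots,q_r$ be polynomials in $m$ variables of degree at most $D$, where $D\ge3$. If $q$ vanishes on their common complex zeros, then $q^e=\sum a_iq_i$ with $e\le D^m$ and $\deg(a_iq_i)\le(1+\deg q)D^m$.*

The degree of a complex algebraic set means the sum of the degrees of its irreducible components.

**Theorem 2.4 (Bézout inequalities [8]).** *Degree is submultiplicative under intersection, and does not increase on passing to the closure of a linear projection. A subset of $\mathbb C^m$ defined by equations of degree at most $d$ has degree at most $d^m$. A set of degree $D$ is defined by equations of degree at most $D$.*

We also need the following known Łojasiewicz inequality.

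**Lemma 2.5.** *If no $x\in\mathbb R^n$ has all $h_j(x)\ge0$, then $\max_j(-h_j)\ge c\rho^{-E}$ on $\mathbb R^n$, for some $c>0$ and $E\le d^{O(n)}$.*

*Proof.* For $r\ge1$ let $y(r)>0$ be the minimum of $\max_j(-h_j)$ on $\{\rho\le r\}$. The set $\{(r,y):y\ge y(r)\}$ is defined using one block of $n$ existential quantifiers. By [2, Theorem 14.16], it has a quantifier-free description by polynomials of degree at most $E=d^{O(n)}$. So each point $(r,y(r))$ is a zero of one of finitely many nonzero polynomials of this degree. Cauchy's root bound gives $y(r)\ge cr^{-E}$ for large $r$. Since $y$ is nonincreasing, the same holds for all $r\ge1$ with a smaller $c$. $\square$

## 3. Certificates for Strict Inequalities

**Theorem 3.1.** *Suppose no $x\in\mathbb R^n$ has all $h_j(x)>0$. Then there are $\sigma_\theta\in\Sigma$ of degree at most $B^{O(1)}$, not all zero, such that*
$$\sum_\theta\sigma_\theta h^\theta=0.\tag{3.1}$$

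Taking $t=1$ and $h_1=-f$ gives the following.

**Corollary 3.2.** *If $f\ge0$ on $\mathbb R^n$, then $\sigma f\in\Sigma$ for some nonzero $\sigma\in\Sigma$ of degree at most $d^{O(n)}$.*

We prove Theorem 3.1 at the end of the section, after a reduction and three lemmas.

### 3.1. Reduction to a Generic Covering

We may assume that $d$ is even. Let $\hat h_j$ be the homogenization of $h_j$ in degree $d$. By Bertini's theorem, generic tuples satisfy:

**(G)** For every coordinate subspace $L\subseteq\mathbb P^n$ and every point of $L$, those $\hat h_j|_L$ that vanish at the point have linearly independent differentials there.

Subtract a small multiple of $\rho^{d/2}$ from each $h_j$, and then make a much smaller generic perturbation. This approximates $h$ by tuples $h'$ that satisfy (G) and have $h_j'<h_j$ on $\mathbb R^n$. An identity (3.1) of bounded degree passes to the limit after normalizing $(\sigma_\theta)$, because SOS polynomials of bounded degree form a closed cone.

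We may therefore assume that (G) holds and that the smooth variety
$$Z=\{(x,w)\in\mathbb C^n\times\mathbb C^t:\ w_j^2=h_j(x)\text{ for all }j\}$$
has no real point. Let $\pi(x,w)=x$, and let $\tau$ denote complex conjugation on $Z$.

For $J\subseteq\{1,\dots,n\}$ and $b\in\mathbb C^{J^c}$, let $Y_J(b)$ be the fiber of $Z\to\mathbb C^{J^c}$ over $b$. Smoothness of a fiber is meant in the sense of the Jacobian criterion. All cohomology has coefficients in $\mathbb F_2$. We use two standard facts.

**(F1)** Each $Y_J(b)$ is nonempty, and its reduced cohomology vanishes outside degree $|J|$.

**(F2)** The direct images of the constant sheaf under $Z\to\mathbb C^{J^c}$ commute with base change. They are locally constant near every $b$ for which $Y_J(b)$ is smooth.

To see this, compactify $Y_J(b)$ as the covering $w_j^2=\hat h_j$ of $\mathbb P^{|J|}$. The part at infinity does not depend on $b$. By (G), the compactification is smooth there and transverse to infinity. So the family is locally trivial near infinity, and (F2) follows from proper base change and Ehresmann's theorem.

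Next, (G) implies that the top degree parts of the equations of $Y_J(b)$ define a weighted homogeneous isolated complete intersection singularity. After rescaling, $Y_J(b)$ is a small deformation of it and retracts onto its part in a Milnor ball. Every fiber of such a deformation, singular or not, is homotopy equivalent to a bouquet of $|J|$-spheres ([7], [13, Ch. 5]). This gives (F1). In particular $Z$ is connected.

### 3.2. Short Paths or Sums of Squares

On $\mathbb P^1$ we use the chordal distance and the Fubini-Study form:
$$\operatorname{dist}(u,v)=\frac{|u-v|}{\sqrt{(1+|u|^2)(1+|v|^2)}},\qquad \omega_{FS}=i\partial\bar\partial\log(1+|u|^2).$$

**Lemma 3.3.** *Let $Q\in\mathbb R[x,u]$ have degree at most $M$, and let $0\ne\Delta\in\mathbb R[x]$. Suppose that over $\{\Delta\ne0\}$ the leading coefficient $\ell$ of $Q$ in $u$ has no zero, and the roots of $Q$ are locally holomorphic in $x$. For $0<\epsilon<1$, at least one of the following holds.*

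*(a) Some $z\in Z$ is joined to $\tau z$ by a path in $\pi^{-1}\{\Delta\ne0\}$ along which every continuously varying root of $Q$ stays in a set of chordal diameter at most $\epsilon$.*

*(b) There is an identity (3.1), with the $\sigma_\theta$ not all zero, of degree $(ntdM/\epsilon)^{O(1)}$.*

*Proof.* Assume that (a) fails. Multiply $Q$ by $\prod_i(u-x_i)$ and $\Delta$ by $h_1\cdots h_t$, and increase $M$ by $n$. Then $U=\pi^{-1}\{\Delta\ne0\}$ is connected, Stein and unramified over $\mathbb C^n$. We equip it with the form $dx/(w_1\cdots w_t)$.

Decomposing a holomorphic function $v$ under the sign changes of the $w_j$ shows that
$$\int_U|v|^2\rho^{-\kappa}d\mu<\infty\ \Longrightarrow\ v=\sum_\theta q_\theta(x)w^\theta\ \text{ with polynomials } q_\theta,\ \deg q_\theta\le\kappa+td.\tag{3.2}$$
Call $v$ *real* if the $q_\theta$ have real coefficients. All weights used to define Hilbert spaces below are $\tau$-invariant, so these spaces have real orthonormal bases.

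*Step 1: a linear system.* Let $u_\alpha$ be the roots of $Q$, with multiplicity, and put
$$\phi=\log|\ell|^2+\sum_\alpha\log(1+|u_\alpha|^2),\qquad \omega=i\partial\bar\partial\phi=\sum_\alpha u_\alpha^*\omega_{FS}.$$
The form $\omega$ is Kähler, since the $x_i$ are among the roots. Landau's inequality for the Mahler measure gives $\phi\le M\log\rho+\text{const}$.

Set $r=\epsilon/(12M)$ and $A=\lceil5nM/r^2\rceil$. Let $\mathcal E$ be the space of holomorphic functions in $L^2(U,e^{-A\phi}d\mu)$. It is finite dimensional by (3.2), and it contains $w_1\cdots w_t\,\ell^A$. Let $p=(p_i)$ be a real orthonormal basis of $\mathcal E$. We claim that
$$\Big|\sum p_i^2\Big|^2\le\tfrac34\,|p|^4\quad\text{on }U.\tag{3.3}$$

*Step 2: proof of (3.3).* Fix $z\in U$. Let $W$ be the set of roots of $Q$ at $z$ and at $\tau z$, so $|W|\le2M$. Put
$$\delta=\max_\alpha\operatorname{dist}(u_\alpha,W),$$
and let $V$ be the component of $\{\delta<3r\}$ that contains $z$.

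Along a path in $V$, each root stays in one component of a union of $2M$ balls of radius $3r$. Such a component has diameter at most $\epsilon$. As (a) fails, $\tau z\notin V$.

Define $\chi=\max(0,\min(1,2-\delta/r))$ on $V$, and $\chi=0$ elsewhere. This function is locally Lipschitz. It equals $1$ near $z$ and $0$ near $\tau z$. Also $|\bar\partial\chi|\le1$ in the metric $\omega/r^2$, and $\bar\partial\chi=0$ where $\delta<r$.

Let $\Lambda(y)=\log y-y+1$ for $y\le1$, and $\Lambda(y)=0$ for $y\ge1$. Put
$$\psi=n\max_\alpha\sum_{c\in W}\Lambda\big(\operatorname{dist}(u_\alpha,c)^2/r^2\big).$$
The function $\Lambda$ is $C^1$ at $1$. On $\mathbb P^1$ we have $i\partial\bar\partial\log\operatorname{dist}(\cdot,c)^2\ge-\omega_{FS}$ and $i\partial\bar\partial\operatorname{dist}(\cdot,c)^2\le\omega_{FS}$. So $i\partial\bar\partial$ of each summand is at least $-2\omega/r^2$, and
$$i\partial\bar\partial(A\phi+\psi)\ge(A-4nM/r^2)\,\omega\ge\omega/r^2 .$$
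Moreover $\psi\le0$, and $\psi=0$ where $\delta\ge r$. Near $z$ we have $e^{\psi(z')}=O(|z'-z|^{2n})$, so $e^{-\psi}$ is not integrable there. The same is true at $\tau z$.

Let $\mathbf p=p(z)$, so that $p(\tau z)=\bar{\mathbf p}$. We may assume $\mathbf p\ne0$. Put $v_0=\sum\bar{\mathbf p}_ip_i$, which has norm $|\mathbf p|$. Theorem 2.1 gives a solution of $\bar\partial v=v_0\bar\partial\chi$ with
$$\int|v|^2e^{-A\phi-\psi}d\mu\le|\mathbf p|^2.$$
The function $v$ is holomorphic near $z$ and $\tau z$, so it vanishes at both points. Hence $\chi v_0-v=\sum c_ip_i$ belongs to $\mathcal E$, and
$$|c|\le2|\mathbf p|,\qquad \sum c_i\mathbf p_i=|\mathbf p|^2,\qquad\sum c_i\bar{\mathbf p}_i=0.$$
Let $\mathbf p'$ be the component of $\mathbf p$ orthogonal to $\bar{\mathbf p}$. Then $|\mathbf p|^2=\sum c_i\mathbf p_i'\le2|\mathbf p||\mathbf p'|$. Since $|\mathbf p'|^2=|\mathbf p|^2-|\sum\mathbf p_i^2|^2/|\mathbf p|^2$, this proves (3.3).

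*Step 3: a vanishing sum of squares.* Let $\mathcal E_k$ be the Euclidean space of real holomorphic functions in $L^2(U,|p|^{-2k}\rho^{-n-1}d\mu)$. It contains $w_1\cdots w_t\,p_1^k$. By (3.2), its elements are polynomials in $(x,w)$ of degree $(kntdAM)^{O(1)}$.

Take $k=8n$, and consider the two maps into $\mathcal E_{k+2}$ given by
$$T_1\big((v_{ij})\big)=\sum_{i,j}p_ip_jv_{ij},\qquad T_2(v)=\Big(\sum_ip_i^2\Big)v,\qquad v_{ij},v\in\mathcal E_k .$$
Apply Theorem 2.2 twice and take real parts. It shows that each element of $\mathcal E_{k+2}$ has a $T_1$-preimage of at most $8/7$ times its norm. Thus $T_1T_1^*\succeq49/64$. On the other hand, (3.3) gives $T_2T_2^*\preceq3/4=48/64$.

If $T$ maps a Euclidean space with orthonormal basis $(e_\beta)$ into $\mathcal E_{k+2}$, then $TT^*$ is a Gram matrix for the function $\sum_\beta(Te_\beta)^2$. For $T_1$ and for $T_2$ this function is the same. It is $(\sum p_i^2)^2$ times the sum of the squares of an orthonormal basis of $\mathcal E_k$. So the positive definite matrix $T_1T_1^*-T_2T_2^*$ is a Gram matrix for the zero function.

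It follows that $\sum_\beta v_\beta^2=0$ for some basis $(v_\beta)$ of $\mathcal E_{k+2}$. Write $v_\beta=\sum_\theta q_{\beta\theta}w^\theta$ and average over the sign changes of $w$. We obtain (3.1) with $\sigma_\theta=\sum_\beta q_{\beta\theta}^2$. $\square$

### 3.3. Short Paths Give Trivial Braids

**Lemma 3.4.** *There is an absolute constant $c_0>0$ with the following property. Let $M\ge2$, and let $\xi_1,\dots,\xi_M:[0,1]\to\mathbb C$ be continuous and pairwise distinct at each time. Suppose that $\xi_i(1)=\overline{\xi_{i'}(0)}$ for a permutation $i\mapsto i'$. Suppose also that each ratio $(\xi_i-\xi_j)/(\xi_k-\xi_l)$, with $i\ne j$ and $k\ne l$, stays in a set of chordal diameter at most $\epsilon=c_0M^{-3}$.*

*Extend the paths to $[0,2]$ by $\xi_i(1+y)=\overline{\xi_{i'}(y)}$. Then $(\xi_1,\dots,\xi_M)$ is a null-homotopic loop in the space of ordered $M$-tuples of distinct points.*

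*Proof.* All implied constants here are absolute. For an ordered pair $e=(i,j)$, put $\delta_e=\xi_i-\xi_j$, $e'=(i',j')$ and $r_e=\delta_{e'}/\delta_e$.

We have $r_e(1)=\overline{r_{e'}(0)}$. So $r_{e'}(0)$ is within chordal distance $\epsilon$ of $\overline{r_e(0)}$. The orbit of $e$ has at most $M^2$ elements, and the product of the $r_e(0)$ over an orbit is $1$. Hence $|r_e|=1+O(M^2\epsilon)$ on $[0,1]$, and
$$\delta_{e''}(0)/\delta_e(0)=r_e(0)\,r_{e'}(0)=1+O(M^2\epsilon).$$

Suppose that $i''\ne i$, and take $e=(i,i'')$. The differences $\delta_e(0),\delta_{e''}(0),\dots$ around the cycle of $i$ under $i\mapsto i''$ sum to zero. But each equals $\delta_e(0)(1+O(M^3\epsilon))$, which is impossible for small $c_0$. So $i''=i$, and we have a loop.

The change of $\arg\delta_e$ on $[0,2]$ is minus the change of $\arg r_e$ on $[0,1]$. It is $O(\epsilon)$ and a multiple of $2\pi$, so it is zero. Thus $\delta_e=\delta_e(0)\exp L_e$, where $L_e$ is continuous and $L_e(0)=L_e(2)=0$.

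Choose a spanning tree of minimal length for the points $\xi_i(0)$. For $0\le\vartheta\le1$, define a loop of $M$-tuples as follows. Its first point is $(1-\vartheta)\xi_1(0)+\vartheta\xi_1$, and its differences along the tree edges are $\delta_e^\vartheta=\delta_e(0)\exp(\vartheta L_e)$. This is a homotopy from a constant loop to the given one. It remains to show that the points stay distinct.

Let $e_0$ be the longest edge on the tree path from $i$ to $j$. By minimality, $|\delta_{e_0}(0)|\le|\delta_{(i,j)}(0)|$. For an edge $e$ on this path, the ratio $q=\delta_e/\delta_{e_0}$ satisfies $|q(0)|\le1$. Therefore $|q-q(0)|\le c\epsilon$ on $[0,2]$, with $c$ absolute. Put $q^\vartheta=\delta^\vartheta_e/\delta^\vartheta_{e_0}$.

If $|q(0)|\le2c\epsilon$, then $|q^\vartheta|\le3c\epsilon$. Otherwise $q/q(0)$ stays within $1/2$ of $1$, and $q^\vartheta/q(0)$ is its principal $\vartheta$-th power. In both cases $q^\vartheta=q(0)+O(\epsilon)$. Summing along the path gives
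$$\delta^\vartheta_{(i,j)}/\delta^\vartheta_{e_0}=\delta_{(i,j)}(0)/\delta_{e_0}(0)+O(M\epsilon)\ne0.\qquad\square$$

### 3.4. Trivial Braids Give Real Points

The next lemma uses only (G).

**Lemma 3.5.** *There are nonzero polynomials $\Pi\in\mathbb R[a_1,\dots,a_n,u]$ and $\Delta\in\mathbb R[a]$, with $\deg\Pi\le B^{O(1)}$, having the following properties.*

*(i) Over $U_0=\{\Delta\ne0\}$, the leading coefficient of $\Pi$ in $u$ has no zero. The distinct roots of $\Pi$ form a covering of $U_0$ with at least two sheets.*

*(ii) Let $\Gamma$ be a path in $\pi^{-1}(U_0)$ from $z$ to $\tau z$, and let $\Gamma_2$ be the loop in $U_0$ given by $\pi\Gamma$ followed by its conjugate. If the distinct roots of $\Pi$ trace a null-homotopic loop of ordered tuples along $\Gamma_2$, then $Z$ has a real point.*

*Proof. Step 1: the polynomial $\Pi$.* Let $J$ be a proper subset of $\{1,\dots,n\}$. The fiber $Y_J(b)$ is singular exactly when some $h_j$, $j\in K$, vanish at a point over $b$ and have linearly dependent gradients in the variables $x_J$. We may take $K$ minimal. Then $|K|\le n$, and one coefficient of the dependence can be normalized to $1$.

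For each $K$, these $b$ form the projection of a set defined by equations of degree at most $d$ in at most $2n$ variables. The closure of this projection misses $0$, because $Y_J(0)$ is smooth by (G) and so are nearby fibers. Apply Theorem 2.4 and multiply over all $K$. We get a real polynomial $D_J$ of degree at most $B^2d^{2n}$ such that $D_J(0)\neq0$, and $Y_J(b)$ is smooth whenever $D_J(b)\ne0$.

Let $\Pi_i(a,u)$ be the product of the $D_J(b)$ over all $J\not\ni i$ and all $b$ with $b_i=u$ and $b_l\in\{0,a_l\}$ for $l\ne i$. Put
$$\Pi=u\prod_i(u-a_i)\,\Pi_i .$$
Then $\deg\Pi\le B^{O(1)}$ and $\Pi_i(0,0)\ne0$.

*Step 2: cell complexes.* Let $S_1,\dots,S_n\subset\mathbb C$ be finite and nonempty. Let $\partial$ denote the subset of $Y_J(b)$ on which $x_j\in S_j$ for some $j\in J$. We claim that
$$H^q(Y_J(b),\partial)=0\quad\text{for }q\ne|J|.\tag{3.4}$$

The constant sheaf on $Y_J(b)\setminus\partial$, extended by zero, has a resolution by the constant sheaves on the *faces* $Y_{J'}(b')$. Here $J'\subseteq J$, the vector $b'$ extends $b$ by elements of the $S_j$, and the face is placed in degree $|J\setminus J'|$. Compare this with the same resolution on $\mathbb C^J$. By (F1), the cone of $\pi^*$ has cohomology only in degree $|J|$. So does the pair $(\mathbb C^J,\partial)$, by the Künneth formula. This proves (3.4).

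Let $Z^{(k)}\subset Z$ be the set where $x_i\in S_i$ for at least $n-k$ indices $i$. By excision and (3.4), $H^q(Z^{(k)},Z^{(k-1)})$ vanishes for $q\ne k$. Therefore the complex
$$\mathcal C^k=H^k(Z^{(k)},Z^{(k-1)})=\bigoplus_{|J|=k}\ \bigoplus_{b\in\prod_{l\notin J}S_l}H^k(Y_J(b),\partial)$$
is quasi-isomorphic to the singular cochain complex of $Z$. The identification is natural in the filtered space.

Write $\mathcal C_0$ for this complex when all $S_i=\{0\}$, and $\mathcal C_a$ when $S_i=\{0,a_i\}$ with $a_i\neq0$. Restriction $\mathcal C_a\to\mathcal C_0$ is a quasi-isomorphism. The summands $\mathcal M_\beta$ of $\mathcal C_a$ are indexed by words $\beta\in\{0,a,*\}^n$. The stars mark $J$, and the other letters specify $b$.

Fix an index $i$ and all letters except the $i$-th. Let $\beta^0,\beta^a,\beta^*$ be the three resulting words, and let $J$ be the set of stars other than $i$. Let $\mathcal N$ be the direct image sheaf whose stalk at $(a,u)$ is $H^{|J|}(Y_J(b),\partial)$, with $b_i=u$. It is constructible. By the resolution above and (F2), it commutes with base change and is locally constant off $\{\Pi_i=0\}$.

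Choose a real $\Delta\ne0$ so that the following hold over $U_0$:

- statement (i) is true;
- $a_i\,\Pi_i(a,0)\,\Pi_i(a,a_i)\ne0$ for all $i$;
- each of the finitely many sheaves $\mathcal N$ is locally constant on the covering $\{\Pi=0\}$.

Each condition fails only over a proper algebraic subset, and we need no bound on $\deg\Delta$. All faces are now smooth. So the $\mathcal C_a$ form a complex of local systems on $U_0$, which maps to the constant complex $\mathcal C_0$.

*Step 3: the monodromy of $\Gamma_2$ on $\mathcal C_a$ is trivial.* It is trivial on $\mathcal M_{0\cdots0}$, which does not depend on $a$. By induction on the number of nonzero letters, it suffices to deduce triviality for $\beta^a$ and $\beta^*$ from triviality for $\beta^0$.

The systems $\mathcal M_{\beta^0}$ and $\mathcal M_{\beta^a}$ are the restrictions of $\mathcal N$ to $u=0$ and $u=a_i$. Let $\mathcal N_a$ be the restriction of $\mathcal N$ to the $u$-line over $a$. The Leray spectral sequence for $x_i$, together with (3.4), gives
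$$H^0(\mathbb C,\{0,a_i\};\mathcal N_a)=0,\qquad H^1(\mathbb C,\{0,a_i\};\mathcal N_a)=\mathcal M_{\beta^*}.\tag{3.5}$$
Since $\mathcal N_a$ is locally constant near $0$ and $a_i$, the first equality shows that it has no nonzero section with finite support.

Pull $\mathcal N$ back along $\Gamma_2$ to $\mathbb C\times S^1$. The loop of roots is null-homotopic. So a homeomorphism over $S^1$ makes all roots of $\Pi$, including $0$ and $a_i$, independent of the point of $S^1$. The sheaf is then locally constant on every circle $\{u\}\times S^1$. Hence it is obtained from $\mathcal N_a$ on $\mathbb C\times[0,1]$ by gluing the ends with an automorphism $\alpha$.

By hypothesis, $\alpha$ is the identity on the stalk at $0$. It is therefore the identity on the connected cofinite set where $\mathcal N_a$ is locally constant. The image of $\alpha-1$ then has finite support, so $\alpha=1$. Thus the sheaf on $\mathbb C\times S^1$ is pulled back from $\mathbb C$.

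This gives trivial monodromy on $\mathcal M_{\beta^a}$. By (3.5) and the same spectral sequence over $S^1$, every class in $\mathcal M_{\beta^*}$ extends to the total space over $S^1$. So the monodromy on $\mathcal M_{\beta^*}$ is trivial as well.

*Step 4: a fixed point.* Let $a=\pi(z)$. Parallel transport along $\pi\Gamma$, followed by $\tau^*:\mathcal C_{\bar a}\to\mathcal C_a$, is an automorphism $\iota$ of $\mathcal C_a$. Its square is the monodromy of $\Gamma_2$, so $\iota^2=1$. The quasi-isomorphism $\mathcal C_a\to\mathcal C_0$ intertwines $\iota$ with $\tau^*$. Therefore
$$\mathbb H^q(\mathbb Z/2,\mathcal C_a)\cong\mathbb H^q(\mathbb Z/2,\mathcal C_0)\cong H^q_{\mathbb Z/2}(Z),$$
where the last group is equivariant cohomology for $\tau$.

The space $\mathcal C_a^0$ consists of the functions on the finite set $Z^{(0)}$, which contains $z$. The constant function $1$ is an $\iota$-invariant cocycle. Evaluation at $z$ is also $\iota$-invariant, because $\Gamma$ ends at $\tau z$. So the trivial module $\mathbb F_2$ is an equivariant direct summand of $\mathcal C_a$, and the groups above are nonzero for every $q\ge0$.

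If $\tau$ had no fixed point, these groups would equal $H^q(Z/\tau)$, which vanishes for $q>2n$. Hence $Z$ has a real point. $\square$

*Proof of Theorem 3.1.* Take $\Pi$ and $\Delta$ from Lemma 3.5. Let $\xi_1,\dots,\xi_M$ be the distinct roots of $\Pi$, and let $\ell$ be the leading coefficient of its squarefree part. Put
$$Q=\ell^{M^4}\prod_{i\ne j,\ k\ne l}\big((\xi_k-\xi_l)u-(\xi_i-\xi_j)\big).$$
The product is symmetric and has degree at most $M^4$ in each root. So $Q$ is a real polynomial in $(a,u)$ of degree $B^{O(1)}$. Its roots are the ratios in Lemma 3.4.

Apply Lemma 3.3 with $\epsilon=c_0M^{-3}$. In case (a), Lemmas 3.4 and 3.5 give a real point of $Z$, contrary to our assumption. So (b) holds. $\square$

## 4. Representations in $P_{N,KKT}$

We first turn Theorem 3.1 into an effective Positivstellensatz.

**Theorem 4.1.** *If $\mathcal F=\emptyset$, then*
$$-1=\sum_\theta\sigma_\theta h^\theta+\sum_i\varphi_ig_i$$
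*with $\sigma_\theta\in\Sigma$ and all terms of degree at most $B^{O(1)}$.*

*Proof.* Replacing the equations by the inequality $-\sum g_i^2\ge0$, we may assume $s=0$. Take $c$ and $E$ from Lemma 2.5, and choose $k=O(n)$ with $d^k\ge E+d+1$.

Introduce variables $X_1,\dots,X_n,y_0,\dots,y_k$, and write $Y=y_k$. For constants $K,R\ge1$, consider the polynomials
$$Y^2(y_0-R)-|X|^2,\qquad y_{i+1}-y_i^d\quad(0\le i<k),\qquad Y^dh_j(X/Y)+Ky_0^dY^{d-1}.\tag{4.1}$$
We fix $K$ below, independently of $R$, and then take $R\ge K/c$.

Suppose all of (4.1) are positive at a real point, and put $x=X/Y$. Then $y_0>R+|x|^2$ and $Y>y_0^{d^k}$. So for every $j$,
$$-h_j(x)<Ky_0^{-E-1}\le c\rho(x)^{-E},$$
which contradicts Lemma 2.5. Thus Theorem 3.1 applies to (4.1). There are $O(n)$ variables and $t+O(n)$ polynomials of degree at most $2d$, so we obtain an identity of degree $B^{O(1)}$.

For parameters $(\xi,\eta)\in[0,1]^{n}\times[0,1]^{k+1}$, substitute
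$$y_0=R+2n+1+2|x|^2+\eta_0,\qquad y_{i+1}=y_i^d+1+\eta_{i+1},\qquad X=Yx+\xi .$$
These are polynomials in $x$ of degree $d^{O(n)}$, with $y_0\in\rho+\Sigma$ and all $y_i\in1+\Sigma$.

The first polynomial in (4.1) becomes
$$Y^2(2n+1+\eta_0)+|Yx-\xi|^2-2|\xi|^2\in1+\Sigma.$$
Those of the second kind become $1+\eta_{i+1}$. For the third kind, expand
$$Y^dh_j(x+\xi/Y)=Y^dh_j(x)+\sum_{l=1}^dY^{d-l}r_{jl}(x,\xi).$$
Since $\rho^d$ is interior to the SOS cone in degree $2d$, there is $K_0\geq0$ with $K_0\rho^d+r_{jl}\in\Sigma$ for all $j,l,\xi$. Also $y_0^dY^{d-1}-\rho^dY^{d-l}\in\Sigma$. So with $K=dK_0+1$, the polynomials of the third kind lie in $1+\Sigma+h_j\Sigma$.

Let $T_N$ be the set of sums $\sum\sigma_\theta h^\theta$ with terms of degree at most $N$, where $N=B^{O(1)}$ is large enough. After substitution, every product of distinct polynomials from (4.1) lies in $1+T_N$. Choose a nonzero square $q^2$ occurring in one of the SOS coefficients of our identity, and let $q_{\xi,\eta}(x)$ be the result of substituting into $q$. The identity shows that $-q_{\xi,\eta}^2\in T_N$.

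The substitution is triangular in $(\xi,\eta)$ with ones on the diagonal. Use the lexicographic order $\xi_1>\dots>\xi_n>\eta_k>\dots>\eta_0$. Then the leading coefficient of $q_{\xi,\eta}$, as a polynomial in $(\xi,\eta)$ over $\mathbb R[x]$, is a nonzero real number. By interpolation, $1$ is a real linear combination of the $q_{\xi,\eta}$ for $(\xi,\eta)$ in a finite grid. By Lagrange's identity, the sum of their squares lies in $c'+\Sigma$ for some $c'>0$. Hence $-1\in T_N$. $\square$

*Remark.* A condition $q\ne0$ is handled by adding the equation $yq=1$, then substituting $y=1/q$ and clearing denominators. So the general Positivstellensatz and the real Nullstellensatz also have singly exponential degree bounds.

The next theorem makes no assumption on the problem.

**Theorem 4.2.** *There is an absolute constant $C$ such that $f-\gamma\in P_{N,KKT}$ for every real $\gamma<f^*$ and every $N\ge B^C$.*

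We need a lemma. Kollár's theorem alone would prove it with an exponent that grows with $s+t$.

**Lemma 4.3.** *There is a nonzero $R\in\mathbb R[T]$ of degree at most $B^{O(1)}$ such that $R(f)\in I_{N,KKT}$ for some $N\le B^{O(1)}$.*

*Proof.* Passing to a basis among the $g_i$ amounts to a linear substitution in $\lambda$. So we may assume $s\le(d+1)^n$. Then $m=n+s+t\le B^{O(1)}$.

For $K\subseteq\{1,\dots,t\}$ with $|K|\le n$, consider the complex solutions of
$$g_1=\dots=g_s=0,\qquad h_j=0\ \ (j\in K),\qquad\nabla f+\sum_i\lambda_i\nabla g_i-\sum_{j\in K}\nu_j\nabla h_j=0.\tag{4.2}$$
The first two groups of equations involve only $x$, and the last consists of $n$ equations. By Theorem 2.4 there are at most $d^{2n}$ irreducible components. On each of them $df=0$, so $f$ is constant (compare [5, Lemma 3.3]). Let $R_0$ be the monic polynomial whose roots are all these constants, for all $K$. It is real and has degree $B^{O(1)}$.

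By a *subsystem* we mean a system (4.2) in which all but at most $n$ multipliers are set to zero. It has at most $2n$ variables. By Theorem 2.3, there are $e,E\le B^{O(1)}$ such that $R_0(f)^e$ is a combination of the equations of each subsystem, with terms of degree at most $E$.

Let $G$ be the vector of generators of $I_{KKT}$. For $\zeta=(x,\lambda,\nu)\in\mathbb C^m$, put $\delta=|G(\zeta)|^{1/2}$. We claim that
$$|R_0(f(x))|^e\le c\,\delta\,(1+|\zeta|)^{E+d},\tag{4.3}$$
with $c$ independent of $\zeta$. This is clear if $\delta\ge1$, so let $\delta<1$.

Call $j$ *active* if $|h_j(x)|\le\delta$. For all other $j$ we have $|\nu_j|\le\delta$. Among the $\nabla g_i(x)$ and the active $\nabla h_j(x)$, choose a basis of their span with maximal volume. By Cramer's rule, each of these gradients is a combination of the basis with coefficients of modulus at most $1$.

We thus obtain a subsystem and multipliers of size $O(|\zeta|)$ at which all its equations have size $O(\delta(1+|\zeta|)^d)$. Evaluating the identity for that subsystem gives (4.3).

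Put $R=R_0^{2e(m+2)}$. If $G$ is identically zero, then $R(f)=0$ by (4.3). Otherwise, (4.3) lets us apply Theorem 2.2 on $\mathbb C^m$ with $v=R(f)$, $p=G$, $k=m+1$ and
$$\varphi=\kappa\log(1+|\zeta|^2),\qquad\kappa=2(m+2)(E+d)+m+1.$$
We get $R(f)=\sum G_iv_i$. The $L^2$ estimate forces the $v_i$ to be polynomials of degree at most $\kappa+(m+1)(d+1)$. Taking real parts of the coefficients finishes the proof. $\square$

*Proof of Theorem 4.2.* Choose $\gamma<\gamma'<f^*$. The set $\mathcal F\cap\{f\le\gamma'\}$ is empty, so Theorem 4.1 gives
$$-1=S_0+(\gamma'-f)S_1,\qquad S_0,S_1\in P_{N_1,KKT},\quad N_1\le B^{O(1)}.$$
Let $R$ be as in Lemma 4.3. We claim that there are $a,b,c\in\mathbb R[T]/(R)$ with
$$T-\gamma=a^2-b^2,\qquad b^2(\gamma'-T)=c^2.$$
By the Chinese Remainder Theorem, it suffices to find them in each local factor.

At a nonreal root of $R$, or a real root greater than $\gamma$, the element $T-\gamma$ is a square. There we take $b=c=0$. At a real root not exceeding $\gamma$, the element $\gamma'-T$ is a square. There we take $a=(T-\gamma+1)/2$, $b=(T-\gamma-1)/2$ and $c=b\sqrt{\gamma'-T}$.

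Represent $a,b,c$ by polynomials of degree at most $\deg R$. Then
$$f-\gamma\equiv a(f)^2+b(f)^2S_0+c(f)^2S_1\pmod{R(f)}.$$
All terms, including the multiple of $R(f)$, have degree $B^{O(1)}$, with a bound independent of $\gamma$. $\square$

## 5. Convergence of the Lower Bounds

**Theorem 5.1.** *There is an absolute constant $C$ with the following property. If some global minimizer of (1.1) satisfies the KKT system (1.2), then*
$$p_N^*=f^*\qquad\text{for all}\quad N\ge\big((1+t/n)\,d\big)^{Cn}.$$

*Proof.* Theorem 4.2 gives $p_N^*\ge f^*$. Every element of $P_{N,KKT}$ is nonnegative at a real solution of (1.2). Evaluating at the minimizer and its multipliers gives $p_N^*\le f^*$. $\square$

*Remarks.* (1) By weak duality, the dual moment relaxations are exact in the same degree.

(2) The KKT hypothesis is necessary for these relaxations [5, Example 4.2]. The products $h^\theta$ cannot be replaced by the $h_j$ alone [5, Example 3.5]. When $I_{KKT}$ is not radical, the supremum defining $p_N^*$ need not be attained; see the remark after the proof of Theorem 3.2 in [5].

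(3) Exponential degree is needed even when $I_{KKT}$ is radical and zero-dimensional. The next example shows this. It adapts the chain of equations of Masser and Philippon recorded in [3].

**Example 5.2.** Let $n\ge3$ and $d\ge2$. Minimize $f=x_1$ subject to
$$g_1=x_1^2-x_1=0,\qquad g_i=x_{i-1}-x_i^d=0\quad(2\le i\le n-1),\qquad g_n=x_{n-1}x_n-1=0.$$
Every complex solution has $x_1=1$, so $f^*=1$. The Jacobian of $g$ is triangular and invertible at each solution. Hence the KKT system holds at the minimizers, and $I_{KKT}$ is radical and zero-dimensional.

Consider the real curve
$$x_n=T,\qquad x_i=T^{-d^{\,n-1-i}}\quad(i<n),\qquad\lambda=(1,0,\dots,0).$$
On it, all generators of $I_{KKT}$ vanish except $g_1$ and $F_1=2x_1$. Both are $O(T^{-d^{n-2}})$ as $T\to\infty$.

If $N\le d^{n-2}$, every element of $I_{N,KKT}$ therefore tends to $0$ along the curve, and so does $f$. Thus $f-\gamma\in P_{N,KKT}$ forces $\gamma\le0$. We conclude that
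$$p_N^*\le0<f^*\qquad\text{for all }N\le d^{n-2}.$$
Here $t=0$, and Theorem 5.1 gives exactness in degree $d^{Cn}$.

## 6. Conclusions

Under the KKT hypothesis of [5], the relaxations $p_N^*$ are exact in a singly exponential degree that depends only on $n$, $d$ and $t$. When $t\le nd^{O(1)}$, the worst-case degree is $d^{\Theta(n)}$.

We have not optimized the constant $C$, and we do not know whether the factor $(1+t/n)^{Cn}$ is needed for larger $t$. We also do not claim that Corollary 3.2 is sharp. The lower bound for Hilbert's 17th problem recalled in [12] is only linear in $n$.
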